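\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cML}{\mathcal{ML}}
\newcommand{\cFML}{\mathcal{FML}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\lt}{\tilde\lambda}
\newcommand{\nt}{\tilde\nu}

\begin{document}

\title{Monotonicity of earthquakes and fixed points of their compositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $n$ measured laminations, not all zero, on a closed surface of genus at
least $2$. We prove that the composition of the left earthquakes along them fixes
a point of Teichm\"uller space if and only if they fill. The fixed point is unique
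when $n\le 3$, while uniqueness fails for every $n\ge4$, in every genus. The case
$n=2$ is Mess's conjecture on the bending laminations of anti-de Sitter convex
cores, which was settled recently, and of which we obtain a two-dimensional proof.
Uniqueness comes from a general property of earthquakes: in every system of shear
coordinates, every left earthquake is a monotone map for the Weil--Petersson
symplectic form.
\end{abstract}

\maketitle

\section{Introduction, main results}

\subsection{Earthquakes.}

Throughout, $S$ is a closed oriented surface of genus $g\ge2$, $\cT$ is its
Teichm\"uller space and $\cML$ is its space of measured laminations. The left
earthquake along $\lambda\in\cML$ is written $E^\lambda:\cT\to\cT$. Measured
laminations $\lambda_1,\dots,\lambda_n$ are said to \emph{fill} $S$ if
$\sum_j i(c,\lambda_j)>0$ for every non-zero $c\in\cML$.

Our main result decides when a composition of left earthquakes has a fixed point,
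and for which numbers of factors that point is always unique.

\begin{theorem}\label{tm:main}
Let $\lambda_1,\dots,\lambda_n\in\cML$, not all zero, and let
$F=E^{\lambda_n}\circ\dots\circ E^{\lambda_1}$.
\begin{enumerate}
\item $F$ has a fixed point in $\cT$ if and only if $\lambda_1,\dots,\lambda_n$
fill $S$. The set of fixed points is then compact.
\item If $n\le3$, then $F$ has at most one fixed point.
\item For every $n\ge4$ and every $g\ge2$, there are weighted multicurves
$\lambda_1,\dots,\lambda_n$ for which $F$ has at least two fixed points.
\end{enumerate}
\end{theorem}

The case $n=2$ is known. It is equivalent to a conjecture of Mess \cite{mess}, see
also \cite[Questions 3.1 and 3.2]{questions}. Bonsante and Schlenker \cite{BS}
proved existence, and uniqueness for small laminations. Uniqueness in general was
proved in 2026 by Prosanov, Schlenker and Smith \cite[Corollary 1.1.9]{PSS}, by
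combining a rigidity theorem for smooth convex surfaces with the strategy that
Dular and Schlenker \cite{DS} had introduced for hyperbolic $3$-manifolds.

Both proofs view the two earthquakes as the two sides of the convex core of an
anti-de Sitter (AdS) $3$-manifold, so they are tied to the number two. To our
knowledge, neither existence nor uniqueness was known for general triples. The
proof given here takes place on the surface, and does not assume the case $n=2$.

\subsection{Earthquake polygons.}

By Thurston's Earthquake Theorem, an ordered pair of points of $\cT$ is joined by
exactly one left earthquake. So $(x_1,\dots,x_n)\in\cT^n$ is the set of vertices
of a closed polygon, whose sides are the laminations defined by
$E^{\lambda_j}(x_j)=x_{j+1}$, with indices modulo $n$. We set
$\Phi_n(x_1,\dots,x_n)=(\lambda_1,\dots,\lambda_n)$. Let $\Delta\subset\cT^n$ be
the set of constant $n$-tuples, and let $\cFML_n\subset\cML^n$ be the open set of
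filling $n$-tuples.

\begin{theorem}\label{tm:polygon}
For every $n\ge2$, $\Phi_n$ is a proper map from $\cT^n\setminus\Delta$ onto
$\cFML_n$. It is a homeomorphism if and only if $n\le3$.
\end{theorem}

Thus an earthquake triangle is determined by its three sides, and filling is the
only condition that they have to satisfy.

\subsection{Monotonicity.}

A maximal geodesic lamination $\nu$ defines shear coordinates, which identify
$\cT$ with an open convex cone in a vector space $\cH(\nu)$. In these coordinates
the Weil--Petersson symplectic form $\omega$ is constant, and earthquakes along
laminations supported in $\nu$ are translations. (We fix the sign of $\omega$ in
Section \ref{sc:prelim}.) The other earthquakes are non-linear, but they all
satisfy one inequality.

\begin{theorem}\label{tm:mono}
Let $\nu$ be a maximal geodesic lamination and let $\lambda\in\cML$. In the shear
coordinates of $\nu$, for all $x,y\in\cT$,
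\begin{equation}\label{eq:mono}
\omega\big(y-x,\;E^\lambda(y)-E^\lambda(x)\big)\ge0 .
\end{equation}
Equality holds if and only if $E^\lambda$ coincides with a translation on the
segment $[x,y]$. If the support of $\lambda$ crosses every leaf of $\nu$, equality
holds only when $x=y$.
\end{theorem}

When $\omega$ is used to identify $\cH(\nu)$ with its dual, \eqref{eq:mono} says
that $E^\lambda$ is a monotone operator in the sense of Minty \cite{minty}. It is
known that earthquakes are the Hamiltonian flows of length functions, and that
these functions are convex in shear coordinates. Convexity makes tangent vectors
turn in the positive direction, but a general convex Hamiltonian flow can turn
them any number of times. The content of Theorem \ref{tm:mono} is that an
earthquake, however long, never completes a half-turn. The number three in Theorem
\ref{tm:main} arises as follows: one of the earthquakes can be made a translation,
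and the two others together turn by less than a full turn.

\subsection{Globally hyperbolic AdS manifolds.}

Mess \cite{mess} showed that a globally hyperbolic maximal compact (GHMC) AdS
structure on $S\times\R$ is determined by its left and right metrics
$\rho_l,\rho_r\in\cT$, which are arbitrary. The measured bending laminations
$\lambda_+,\lambda_-$ of the upper and lower boundaries of its convex core satisfy
\begin{equation}\label{eq:mess}
\rho_l=E^{2\lambda_+}(\rho_r),\qquad \rho_r=E^{2\lambda_-}(\rho_l).
\end{equation}
Theorem \ref{tm:polygon} for $n=2$ is therefore Mess's bending conjecture.

Theorem \ref{tm:mono} also gives a rigidity statement in which one of the two
surfaces need not be convex. Each maximal lamination $\nu$ is realized in the
manifold by a pleated surface. By \cite[Theorem 1]{MV}, its bending cocycle is
$\frac12(\rho_l-\rho_r)\in\cH(\nu)$, up to a sign convention.

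\begin{cor}\label{cr:ads}
Suppose that the support of $\lambda\in\cML$ crosses every leaf of the maximal
lamination $\nu$. Then a GHMC AdS structure with upper bending lamination
$\lambda$ is determined by the bending cocycle of its pleated surface along $\nu$.
\end{cor}

The uniqueness in Mess's conjecture is the case where this pleated surface is the
lower boundary of the convex core. We consider only smooth closed surfaces, and do
not address the version with particles raised in \cite[\S3.3]{questions}.

\subsection{Outline of the proof.}

The main step is Proposition \ref{pr:main}. A tangent vector to $\cT$ can be
written as a shear along either of two transverse maximal laminations. We show
that the intersection number of these two shears, which are signed objects, is
minus an explicit sum of squares. The computation relies on Bonahon's calculus of
transverse cocycles \cite{bonahon}, which Gendulphe \cite{gendulphe} used in a
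related way to differentiate length functions.

It follows that the differential of a generic earthquake never has the eigenvalue
$-1$. In Section \ref{sc:mono} we deduce Theorem \ref{tm:mono} by following its
Cayley transform along the flow, a standard device for positive paths of
symplectic matrices (compare \cite{ekeland}).

Existence is independent of this. As in \cite{BS}, it comes from a compactness
statement and a degree computation for small laminations. We replace the AdS
estimate of \cite{BS} by an action estimate, modelled on the one for periodic
orbits of subquadratic convex Hamiltonians in \cite[Chapter 3]{MW}. This is done
in Section \ref{sc:compact}. The proofs are completed in Section \ref{sc:proofs}.

\section{Preliminaries}\label{sc:prelim}

\subsection{Earthquakes and length functions.}

We write $\ell_\lambda:\cT\to\R$ for the length of a measured lamination or of a
closed curve. The following facts will be used.

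\begin{itemize}
\item[(E1)] For $x,y\in\cT$ there is a unique $\lambda\in\cML$ with
$E^\lambda(x)=y$, and it depends continuously on $(x,y)$
\cite{thurston-earthquakes,kerckhoff}.

\item[(E2)] The maps $E^{t\lambda}$, $t\ge0$, form the flow of a vector field
$e^\lambda$. There is a constant non-zero multiple $\omega$ of the
Weil--Petersson form such that
\[
d\ell_\lambda=\omega(\,\cdot\,,e^\lambda)\quad\text{for all }\lambda\in\cML
\]
\cite{wolpert}. The function $\ell_\lambda$ is real-analytic
\cite{kerckhoff-analytic}, and depends continuously on $\lambda$ in the $C^\infty$
topology \cite[\S3.2]{BS}. Hence $E^{t\lambda}(x)$ is analytic in $(t,x)$, and
$E^\lambda$ and its differential depend continuously on $\lambda$.

\item[(E3)] For a closed geodesic $\gamma$ we have
$d\ell_\gamma(e^\lambda)=\int_\gamma\cos\theta\,d\lambda$, where $\theta$ is the
oriented angle between $\gamma$ and the leaves of $\lambda$ \cite{kerckhoff}. By
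continuity, $|\ell_c\circ E^\lambda-\ell_c|\le i(c,\lambda)$ for all $c\in\cML$.
\end{itemize}

The next lemma is a uniform version of the properness used by Kerckhoff
\cite{kerckhoff}.

\begin{lemma}\label{lm:proper}
Let $K\subset\cFML_n$ be compact and let $C>0$. The set of $x\in\cT$ such that
$\sum_j\ell_{\lambda_j}(x)\le C$ for some $(\lambda_j)\in K$ is relatively
compact.
\end{lemma}

\begin{proof}
Otherwise a sequence $x_k$ of such points converges to a point $[c]$ of Thurston's
boundary. There are then $\epsilon_k\to0$ such that
$\epsilon_k\ell_\mu(x_k)\to i(c,\mu)$, uniformly for $\mu$ in compact subsets of
$\cML$ \cite{bonahon-currents}. So $\sum_j i(c,\lambda_j)=0$ for some element of
$K$, which is impossible.
\end{proof}

\subsection{Shear coordinates.}

Let $\nu$ be a maximal geodesic lamination, and let $\nt$ be its lift to the
universal cover. The components of the complement of $\nt$ are open ideal
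triangles, called \emph{plaques}. A \emph{transverse cocycle} is a real function
$\alpha(P,Q)$ of pairs of plaques which is symmetric, invariant under $\pi_1S$,
and satisfies $\alpha(P,Q)=\alpha(P,P')+\alpha(P',Q)$ when $P'$ separates $P$ from
$Q$. We put $\alpha(P,P)=0$. Transverse cocycles form a vector space $\cH(\nu)$.

\begin{itemize}
\item[(S1)] The shear map $\sigma_\nu:\cT\to\cH(\nu)$ is a real-analytic
diffeomorphism onto an open convex cone. If $\mu\in\cML\setminus\{0\}$ is
supported in $\nu$, then in these coordinates $E^\mu$ is a translation and
$\ell_\mu$ is a linear form. The cone is the set where all these linear forms are
positive \cite{bonahon}.

\item[(S2)] The form $\omega$ has constant coefficients in these coordinates
\cite{SB}.

\item[(S3)] For every $\lambda\in\cML$, the function $\ell_\lambda$ is convex in
these coordinates. It is strictly convex if the support of $\lambda$ crosses every
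leaf of $\nu$. See \cite{BBFS,theret}, and \cite[Theorem 3]{MV} for this
formulation.

\item[(S4)] In these coordinates $\ell_\lambda(sx)\le s\,\ell_\lambda(x)$ for all
$s\ge1$, because the stretch map from $x$ to $sx$ is $s$-Lipschitz
\cite{thurston-stretch}.
\end{itemize}

\subsection{Sums over plaques.}\label{ssc:sums}

Fix $x\in\cT$, and identify the universal cover with the hyperboloid
$\mathbb H^2\subset\R^{2,1}$. We write $\langle\cdot,\cdot\rangle$ for the
Minkowski product, and $|\cdot|$ for an auxiliary Euclidean norm.

Given distinct plaques $P_0,P_1$, the \emph{interval} $J=[P_0,P_1]$ is the set of
leaves that separate them, ordered from $P_0$ to $P_1$. Its first and last leaves
are denoted by $P_0^+$ and $P_1^-$. A plaque $P$ separating $P_0$ from $P_1$ has
two sides $P^-<P^+$ in $J$. For $l\in J$, let $N(l)\in\R^{2,1}$ be the unit normal
to $l$ that points towards $P_1$. For a cocycle $\alpha$ we put
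$\alpha(J)=\alpha(P_0,P_1)$. A \emph{primitive} of $\alpha$ on $J$ is a function
of the form $A(P)=\alpha(P_0,P)+\mathrm{const}$.

Let $\kappa$ be a geodesic segment from a point of $P_0$ to a point of $P_1$, and
let $d_P$ be the length of $\kappa\cap P$. The set $\kappa\cap\nt$ has measure
zero, and $N$ is a Lipschitz function on it. By the estimates of
\cite[\S1]{bonahon},
\begin{equation}\label{eq:gaps}
\sum_P d_P^{\,\epsilon}<\infty\quad\text{for all }\epsilon>0,
\qquad |A(P)|\le C(1+|\log d_P|).
\end{equation}
For a Lipschitz function $\phi$ on $J$, we can therefore define
\begin{equation}\label{eq:int}
\int_J\phi\,dA=A(P_1)\phi(P_1^-)-A(P_0)\phi(P_0^+)
-\sum_P A(P)\big(\phi(P^+)-\phi(P^-)\big),
\end{equation}
where $P$ runs over the plaques separating $P_0$ from $P_1$. The same formula
defines $\int_J\phi\,d(A^2)$. This expression is additive in $J$. It vanishes when
$A$ is constant, since $\kappa\cap\nt$ has measure zero.

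Identify $\mathfrak{sl}_2(\R)$ with $\R^{2,1}$, so that the unit normal to a
geodesic generates the positive unit shear along it. Then
$T_x\cT=H^1(\pi_1S,\R^{2,1})$. The derivative of the shearing maps of
\cite{bonahon} is computed in \cite{SB}, with the following result.

\begin{itemize}
\item[(S5)] Let $\xi\in T_x\cT$ and $\alpha=d\sigma_\nu(\xi)$. There is a function
$U$ from the plaques to $\R^{2,1}$, unique up to an additive constant, such that
\[
U(P_1)-U(P_0)=\int_{[P_0,P_1]}N\,dA
\]
for all distinct $P_0,P_1$, where $A$ is a primitive of $\alpha$. The group
cocycle $\gamma\mapsto U(\gamma P)-\gamma U(P)$ does not depend on $P$, and it
represents $\xi$.
\end{itemize}

We call $U$ a \emph{potential} of $\alpha$. The cocycle can be recovered from its
potential by a summation by parts.

\begin{lemma}\label{lm:parts}
On an interval $J=[P_0,P_1]$ we have $|U(P)|\le C(1+|\log d_P|)$. Moreover, if
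$H=w-aU$ with $w\in\R^{2,1}$ and $a\in\R$, then
\[
a\,\alpha(J)=\langle H(P_0),N(P_0^+)\rangle-\langle H(P_1),N(P_1^-)\rangle
+\sum_P\langle H(P),N(P^+)-N(P^-)\rangle ,
\]
and the series converges absolutely.
\end{lemma}

\begin{proof}
Extend $N$ to a Lipschitz function on $\kappa$, constant on the two end gaps and
affine on the other gaps. The leaves $P^-$ and $P^+$ are asymptotic, so
$\langle N(P^-),N(P^+)\rangle=1$. Hence $\langle N,N\rangle=1$ on all of $\kappa$,
and $\langle N,N'\rangle=0$ almost everywhere.

View $A$ and $U$ as functions defined almost everywhere on $\kappa$. By
\eqref{eq:gaps}, $A$ is integrable. By \eqref{eq:int}, $U=AN-Y$, where $Y$ is
absolutely continuous and $Y'=AN'$. This gives the bound on $U$, and hence the
convergence. The function $\langle U,N\rangle-A=-\langle Y,N\rangle$ is absolutely
continuous, with derivative $-\langle Y,N'\rangle=\langle U,N'\rangle$. So
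$\langle H,N\rangle+aA$ is absolutely continuous, with derivative
$\langle H,N'\rangle$. Integrating over $\kappa$ gives the formula.
\end{proof}

\section{Comparing two systems of shear coordinates}\label{sc:main}

\subsection{The main estimate.}

In this section $\lambda$ and $\nu$ are maximal geodesic laminations with no leaf
in common. We use the letter $P$ for plaques of $\lt$, and $R$ for plaques of
$\nt$.

\begin{prop}\label{pr:main}
There is a bilinear form $I:\cH(\lambda)\times\cH(\nu)\to\R$ such that, for every
$x\in\cT$ and every non-zero $\xi\in T_x\cT$,
\[
I\big(d\sigma_\lambda(\xi),d\sigma_\nu(\xi)\big)<0 .
\]
\end{prop}

The important point is that $I$ does not depend on $x$. It is the extension to
cocycles of the intersection number of transverse measures.

\subsection{Boxes and corners.}

No leaf of $\lt$ shares an endpoint with a leaf of $\nt$. Indeed, two asymptotic
leaves would accumulate in $S$ on a common leaf of $\lambda$ and $\nu$.

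A \emph{box} is a product $J\times J'$ of an interval $J$ of $\lt$ and an interval
$J'$ of $\nt$, such that each leaf of $J$ crosses each leaf of $J'$. Small boxes
form a basis of compact open subsets of $\lambda\cap\nu\subset S$, and the
difference of two small boxes is a finite disjoint union of boxes. Since
$\lambda\cap\nu$ is compact, we can fix finitely many disjoint boxes
$J_b\times J'_b$ whose union contains exactly one representative of each
$\pi_1S$-orbit of crossing pairs of leaves. This property only involves the circle
at infinity, so it holds for all hyperbolic metrics at once. We define
\[
I(\alpha,\beta)=\sum_b\alpha(J_b)\,\beta(J'_b).
\]

Now fix $x\in\cT$. A \emph{corner} $c$ is a plaque $R$ of $\nt$ together with one
of its ideal vertices. There are $12g-12$ orbits of corners, and their stabilizers
are trivial. Use the upper half-plane model in which $R$ has vertices $0,1,\infty$
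and the chosen vertex is $\infty$. Let $\Lambda_c$ be the set of leaves of $\lt$
that cross both vertical sides of $R$. They are nested half-circles, which we
order by their Euclidean radius $r$. Every leaf of $\lt$ that meets $R$ belongs to
$\Lambda_c$ for exactly one corner $c$ of $R$.

As no leaf of $\lt$ ends at $0$, $1$ or $\infty$, the set $\Lambda_c$ is open and
closed in the space of leaves. Moreover $r$ is unbounded on it. To see this, note
that a vertical side of $R$ meets $\lt$ at arbitrarily large heights, since
$\infty$ is not a vertex of a plaque of $\lt$. Both endpoints of the corresponding
leaves tend to $\infty$, or else these leaves would accumulate on a leaf ending at
$\infty$. So they eventually belong to $\Lambda_c$.

It follows that $\Lambda_c$ has a first leaf, and that this leaf is a side of a
plaque $P_c$ lying below it. We say that a plaque of $\lt$ is \emph{in the corner}
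$c$ if it separates $P_c$ from $\infty$. Such a plaque has two sides $P^-<P^+$ in
$\Lambda_c$.

Let $v_c\in\R^{2,1}$ be the sum of the outward unit normals to the two vertical
sides of $R$. Let $l\in\Lambda_c$ have center $a$, and let its normal $N(l)$ point
towards $\infty$. The cosines of the angles between $N(l)$ and the two outward
normals are $a/r(l)$ and $(1-a)/r(l)$. Therefore
\begin{equation}\label{eq:radius}
\langle N(l),v_c\rangle=\frac1{r(l)} .
\end{equation}

\begin{lemma}\label{lm:squares}
Let $\xi\in T_x\cT$, $\alpha=d\sigma_\lambda(\xi)$ and $\beta=d\sigma_\nu(\xi)$.
Then
\begin{equation}\label{eq:squares}
I(\alpha,\beta)=-\frac12\sum_c\ \sum_{P\text{ in }c}
\alpha(P_c,P)^2\left(\frac1{r(P^-)}-\frac1{r(P^+)}\right),
\end{equation}
where $c$ runs over representatives of the orbits of corners.
\end{lemma}

\subsection{Proof of the main estimate.}

\begin{proof}[Proof of Lemma \ref{lm:squares}]
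Let $U$ and $V$ be potentials of $\alpha$ and $\beta$. Their group cocycles both
represent $\xi$, so they are equal after a constant is added to $V$. Then
\[
f(P,R)=U(P)-V(R)
\]
satisfies $f(\gamma P,\gamma R)=\gamma f(P,R)$ for all $\gamma\in\pi_1S$.

\smallskip\noindent\emph{Step 1: integrating $f$ against $\alpha$.}
Let $J=[P_0,P_1]$ be an interval of $\lt$, let $A$ be a primitive of $\alpha$ on
$J$, and let $R$ be a plaque of $\nt$. Define
\[
M(J,R)=A(P_1)f(P_1,R)-A(P_0)f(P_0,R)-\frac12\int_JN\,d(A^2)\ \in\R^{2,1}.
\]
Formally, this is $\int_Jf\,dA$ integrated by parts.

If $A$ is replaced by $A+a$, the first two terms together change by
$a(U(P_1)-U(P_0))$, and the last one changes by $-a\int_JN\,dA$. So by (S5),
$M(J,R)$ does not depend on the primitive. Reversing $J$ replaces $A$ by $-A$ and
$N$ by $-N$, and again leaves $M(J,R)$ unchanged. It is now clear that $M$ is
additive in $J$ and equivariant under $\pi_1S$. Finally,
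\begin{equation}\label{eq:M}
M(J,R)=w_J-\alpha(J)V(R),
\end{equation}
where the vector $w_J$ does not depend on $R$.

\smallskip\noindent\emph{Step 2: one box.}
Let $J\times J'$ be one of our boxes, with $J'=[R_0,R_1]$. Let $o_0$ and $o_1$ be
the outward unit normals of $R_0$ and $R_1$ along their sides in $J'$. If $R$
separates $R_0$ from $R_1$, its two sides in $J'$ define a corner $c(R)$. We have
$J\subset\Lambda_{c(R)}$ and $N(R^+)-N(R^-)=v_{c(R)}$. In view of \eqref{eq:M},
Lemma \ref{lm:parts} applies to $\beta$ and $H=M(J,\cdot)$. It gives
\begin{equation}\label{eq:box}
\alpha(J)\beta(J')=\langle M(J,R_0),o_0\rangle+\langle M(J,R_1),o_1\rangle
+\sum_R\langle M(J,R),v_{c(R)}\rangle ,
\end{equation}
with absolute convergence.

\smallskip\noindent\emph{Step 3: regrouping by corners.}
We add the identities \eqref{eq:box} over all boxes. Fix a corner $c$, with plaque
$R$. For $l\in\Lambda_c$, each endpoint of the arc $l\cap R$ lies in exactly one
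translate $J\times[R_0,R_1]$ of a box. Either $R$ separates $R_0$ from $R_1$, and
then both endpoints lie in that translate, or $R$ is one of $R_0,R_1$. Let
$\Lambda_c^0$ be the set of leaves for which the second case occurs. It then
occurs at both endpoints.

Consider the first two terms of \eqref{eq:box}. The leaves of $J$ that enter $R_0$
are shared between at most two corners of $R_0$, and we split $M(J,R_0)$
accordingly. We do the same for $R_1$. Translate all the pieces to the chosen
representatives of the corners. For each of the two sides of $c$, the pieces
attached to that side form a partition of $\Lambda_c^0$ into finitely many
intervals. Since $v_c$ is the sum of the two outward normals, the total
contribution of these terms to $c$ is $\langle M(\Lambda_c^0,R),v_c\rangle$, where
$M$ is extended by additivity.

The remaining terms attached to $c$ are of the form $\langle M(J_k,R),v_c\rangle$.
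Here the $J_k$ are translates of the intervals $J_b$, and they form a partition of
$\Lambda_c\setminus\Lambda_c^0$. They are compact and open, so the partition is
locally finite, and we can number them $J_1,J_2,\dots$ in increasing order. For
large $k$, the union $\Lambda_c^0\cup J_1\cup\dots\cup J_k$ is an interval
$[P_c,P_k]$, where $P_k$ is the upper end plaque of $J_k$. We conclude that
\begin{equation}\label{eq:limit}
I(\alpha,\beta)=\sum_c\lim_{k\to\infty}\langle M([P_c,P_k],R),v_c\rangle ,
\end{equation}
and that each of these limits exists.

\smallskip\noindent\emph{Step 4: one corner.}
Take the primitive $A(P)=\alpha(P_c,P)$, which vanishes at $P_c$. By
\eqref{eq:int} and \eqref{eq:radius},
\begin{equation}\label{eq:corner}
\begin{split}
\langle M([P_c,P_k],R),v_c\rangle={}&A(P_k)\langle f(P_k,R),v_c\rangle
-\frac{A(P_k)^2}{2\,r(P_k^-)}\\
&-\frac12\sum_{P}A(P)^2\left(\frac1{r(P^-)}-\frac1{r(P^+)}\right),
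\end{split}
\end{equation}
where $P$ runs over the plaques separating $P_c$ from $P_k$. The last sum is
monotone in $k$. So it suffices to show that the first two terms tend to $0$ along
a subsequence.

The numbers $\alpha(J_k)$ take finitely many values, hence $A(P_k)=O(k)$. Let
$d_k$ be the length of the arc $P_k^-\cap R$, and translate the box containing
this arc back to the chosen box $J_b\times J'_b$. This does not change scalar
products. The arc becomes a gap of $\nt$ on one of finitely many compact segments,
namely the segments along which the two extreme leaves of $J_b$ cross $J'_b$.
Different values of $k$ give different gaps. By \eqref{eq:gaps},
$\sum_kd_k^{1/3}<\infty$, so $d_k\le k^{-3}$ along a subsequence.

After this translation, $U(P_k)$ and $N(P_k^-)$ take finitely many values. We have
$|v_c|\le Cd_k$, because the normal to $\nt$ is Lipschitz, and
$|V(R)|\le C(1+|\log d_k|)$ by Lemma \ref{lm:parts}. Therefore
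\[
|\langle f(P_k,R),v_c\rangle|\le Cd_k(1+|\log d_k|),\qquad
\frac1{r(P_k^-)}=\langle N(P_k^-),v_c\rangle\le Cd_k .
\]
Along the subsequence, the first two terms of \eqref{eq:corner} are
$O(k^{-2}\log k)$ and $O(k^{-1})$. Together with \eqref{eq:limit}, this proves
\eqref{eq:squares}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:main}]
Since $r(P^-)<r(P^+)$, the right-hand side of \eqref{eq:squares} is non-positive.
If it vanishes, then $\alpha(P_c,P)=0$ for every corner $c$ and every plaque $P$
in $c$. So $\alpha$ vanishes on all intervals contained in some $\Lambda_c$. The
sets $\Lambda_c$ are open and cover the space of leaves of $\lt$, so every
interval can be subdivided into finitely many such intervals. Hence $\alpha=0$,
and $\xi=0$.
\end{proof}

\section{Monotonicity}\label{sc:mono}

We fix a maximal lamination $\nu$ and work in its shear coordinates. All tangent
spaces are identified with $\cH(\nu)$, and Hessians are taken in these
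coordinates. Given $\lambda\in\cML$ and $x\in\cT$, we put
\[
x_t=E^{t\lambda}(x),\qquad W_t=d_xE^{t\lambda}:\cH(\nu)\to\cH(\nu).
\]
By (E2) and (S2), $W_t$ preserves $\omega$. Differentiating the relation
$d\ell_\lambda=\omega(\cdot,e^\lambda)$ gives, for all $\xi$,
\begin{equation}\label{eq:hess}
\omega(W_t\xi,\dot W_t\xi)=\Hess_{x_t}\ell_\lambda\,(W_t\xi,W_t\xi).
\end{equation}

\subsection{The Cayley transform.}

\begin{lemma}\label{lm:cayley}
Suppose that $1+W_t$ is invertible for all $t\in[0,1]$. Then
$\omega(\xi,W_1\xi)\ge0$ for all $\xi$. If equality holds, then $W_1\xi=\xi$ and
$\Hess_x\ell_\lambda(\xi,\xi)=0$.
\end{lemma}

\begin{proof}
Let $\eta=\xi+W_1\xi$, and define
\[
\xi_t=(1+W_t)^{-1}\eta,\qquad \zeta_t=W_t\xi_t,\qquad q(t)=\omega(\xi_t,\zeta_t).
\]
Then $q(0)=0$ and $q(1)=\omega(\xi,W_1\xi)$. Since $\xi_t+\zeta_t=\eta$, we have
$\dot\zeta=-\dot\xi$, so
\[
\dot q=\omega(\dot\xi,\zeta)+\omega(\xi,\dot\zeta)
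=\omega(\zeta,\dot\zeta)-\omega(\xi,\dot\xi).
\]
Now $\dot\zeta=\dot W\xi+W\dot\xi$, and
$\omega(W\xi,W\dot\xi)=\omega(\xi,\dot\xi)$. So \eqref{eq:hess} gives
\[
\dot q(t)=\Hess_{x_t}\ell_\lambda\,(\zeta_t,\zeta_t),
\]
which is non-negative by (S3). Hence $q(1)\ge0$.

If $q(1)=0$, then $\zeta_t$ lies in the kernel of the non-negative form
$\Hess_{x_t}\ell_\lambda$ for all $t$. This means that $\dot W_t\xi_t=0$.
Differentiating $(1+W_t)\xi_t=\eta$, we find that $\xi_t$ is constant, and so is
$\zeta_t$. Both are equal to $\eta/2$, and the last assertion follows.
\end{proof}

\subsection{Earthquakes never complete a half-turn.}

\begin{lemma}\label{lm:half}
For all $\lambda\in\cML$, $x\in\cT$ and $t\ge0$, the map $1+W_t$ is invertible.
\end{lemma}

\begin{proof}
Suppose first that the support of $\lambda$, which we also denote by $\lambda$, is
maximal and has no leaf in common with $\nu$. For $y\in\cT$, let
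\[
D_y=d_y\sigma_\nu\circ(d_y\sigma_\lambda)^{-1}:\cH(\lambda)\to\cH(\nu).
\]
Since $E^{t\lambda}$ is a translation in the coordinates $\sigma_\lambda$, we have
$W_t=D_{x_t}D_x^{-1}$. Apply Proposition \ref{pr:main} at $x$ and at $x_t$. For
every $\alpha\ne0$, we get
\[
I\big(\alpha,(D_x+D_{x_t})\alpha\big)<0 .
\]
So $1+W_t=(D_x+D_{x_t})D_x^{-1}$ is invertible.

Such laminations are dense in $\cML$. Indeed, those with maximal support are
dense. A maximal support is connected, hence minimal, so it shares no leaf with
$\nu$ unless it equals $\nu$; and the measures supported in $\nu$ form a nowhere
dense set. By Lemma \ref{lm:cayley} and the continuity in (E2), we obtain
\begin{equation}\label{eq:weak}
\omega(\xi,d_yE^\mu\,\xi)\ge0
\quad\text{for all }\mu\in\cML,\ y\in\cT,\ \xi\in\cH(\nu).
\end{equation}

Now let $\lambda$ be arbitrary. Suppose that $W_s\xi=-\xi$ for some $s>0$. For
$t\ge s$, apply \eqref{eq:weak} to the earthquake from $x$ to $x_t$ and to the one
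from $x_s$ to $x_t$. This gives
\[
\omega(\xi,W_t\xi)\ge0,\qquad \omega(-\xi,W_t\xi)\ge0 .
\]
Let $B=W_tW_s^{-1}=d_{x_s}E^{(t-s)\lambda}$, so that $B\xi=-W_t\xi$. The quadratic
form $\omega(\cdot,B\,\cdot)$ is non-negative by \eqref{eq:weak}, and we have just
seen that it vanishes at $\xi$. So $\xi$ is in its kernel: for all $\eta$,
\[
0=\omega(\xi,B\eta)+\omega(\eta,B\xi)=\omega(B^{-1}\xi-B\xi,\eta).
\]
Thus $(1+B)(B\xi-\xi)=0$. For $t$ close to $s$ the map $1+B$ is invertible, so
$B\xi=\xi$, that is, $W_t\xi=-\xi$. By analyticity in $t$, this also holds at
$t=0$. Hence $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:mono}]
Let $\delta=y-x$. The segment $[x,y]$ lies in $\cT$ by (S1), and
\[
\omega\big(\delta,E^\lambda(y)-E^\lambda(x)\big)
=\int_0^1\omega\big(\delta,d_{x+s\delta}E^\lambda\,\delta\big)\,ds .
\]
By Lemmas \ref{lm:cayley} and \ref{lm:half}, the integrand is non-negative. If the
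integral is zero, the same lemmas show that $dE^\lambda\,\delta=\delta$ and
$\Hess\ell_\lambda(\delta,\delta)=0$ along the segment. So $E^\lambda$ is a
translation on $[x,y]$, and $\ell_\lambda$ is affine there. If the support of
$\lambda$ crosses every leaf of $\nu$, the strict convexity in (S3) forces $x=y$.
Conversely, if $E^\lambda$ is a translation on $[x,y]$, the left-hand side is
$\omega(\delta,\delta)=0$.
\end{proof}

\section{Compactness}\label{sc:compact}

For $(\lambda_j)\in\cML^n$ and $t\in[0,1]$, we put
$F_t=E^{t\lambda_n}\circ\dots\circ E^{t\lambda_1}$.

\begin{prop}\label{pr:compact}
Let $K\subset\cFML_n$ be compact. There is a compact subset of $\cT$ which
contains all the fixed points of $F_t$, for all $(\lambda_j)\in K$ and all
$t\in(0,1]$.
\end{prop}

\begin{proof}
Choose simple closed curves $\gamma_1,\dots,\gamma_p$ that fill $S$. The function
$h=\sum_q\ell_{\gamma_q}$ is proper by Lemma \ref{lm:proper}. For each $q$, extend
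$\gamma_q$ to a maximal lamination $\nu_q$ by adding finitely many leaves that
spiral towards it. By (S1), the shear coordinates of $\nu_q$ identify $\cT$ with
the open half-space where the linear form $\ell_{\gamma_q}$ is positive. Fix a
norm on each $\cH(\nu_q)$, and a point $x_*\in\cT$. The constants below depend
only on these choices and on $K$. Since $h$ is convex and proper, it grows at
least linearly in each of the $p$ charts:
\begin{equation}\label{eq:growth}
|y|\le C(1+h(y))\quad\text{for all }y\in\cT .
\end{equation}

A fixed point of $F_t$ is the starting point of a closed path $x(s)$,
$s\in[0,n]$, with $\dot x=t\,e^{\lambda_j}$ on $[j-1,j]$. By (E3), each of the
functions $\ell_{\gamma_q}$ and $\ell_{\lambda_j}$ varies by at most $C$ along
this path. Let $L=h(x(0))$. Since $h$ is proper, we may assume that $L$ is larger
than any given constant. Choose $q$ such that $\ell_{\gamma_q}(x(0))\ge L/p$, and
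work in the chart $\nu_q$.

\smallskip\noindent\emph{The speed is bounded.}
By \eqref{eq:growth}, the rescaled path $x(s)/L$ stays in a fixed compact subset
\[
Q=\{y:\ |y|\le C,\ \ell_{\gamma_q}(y)\ge1/(2p)\}
\]
of the half-space. Let $Q'$ be a closed $\epsilon$-neighborhood of $Q$ which is
still contained in the half-space. By (S4), $0\le\ell_{\lambda_j}\le CL$ on $LQ'$.
For $y\in LQ$ and $|z|\le\epsilon L$, convexity gives
\[
d_y\ell_{\lambda_j}(z)\le\ell_{\lambda_j}(y+z)-\ell_{\lambda_j}(y)\le CL .
\]
So $d\ell_{\lambda_j}$ is bounded on $LQ$, independently of $L$. By (E2) and (S2),
the same holds for $e^{\lambda_j}$. Hence
\[
|\dot x(s)|\le Ct,\qquad |x(s)-x(0)|\le Ct .
\]

\smallskip\noindent\emph{The lengths are bounded.}
For $s\in[j-1,j]$, convexity and (E2) give
\[
\ell_{\lambda_j}(x(s))\le\ell_{\lambda_j}(x_*)
+\frac1t\,\omega\big(x(s)-x_*,\dot x(s)\big).
\]
We integrate over $[0,n]$. As the path is closed, $x_*$ can be replaced by $x(0)$
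in the last term. This yields
\[
\sum_j\int_{j-1}^j\ell_{\lambda_j}(x(s))\,ds
\le C+\frac1t\int_0^n\omega\big(x(s)-x(0),\dot x(s)\big)\,ds\le C+Ct .
\]
So $\sum_j\ell_{\lambda_j}(x(0))$ is bounded, and we conclude with Lemma
\ref{lm:proper}.
\end{proof}

\section{Proofs of the main results}\label{sc:proofs}

\subsection{Proof of Theorem \ref{tm:main}: existence.}

Suppose that $\lambda_1,\dots,\lambda_n$ fill $S$. The set of fixed points of $F$
is closed, so it is compact by Proposition \ref{pr:compact}. In any system of
shear coordinates, consider the vector fields
\[
X_t(x)=\frac{F_t(x)-x}{t}\quad(0<t\le1),\qquad X_0=\sum_je^{\lambda_j}.
\]
They depend continuously on $(t,x)\in[0,1]\times\cT$. The function
$\ell=\sum_j\ell_{\lambda_j}$ is convex and proper. For a Euclidean structure on
the chart, $X_0$ is the image of $\nabla\ell$ under a fixed linear isomorphism. So
the zeros of $X_0$ are the minima of $\ell$. By Proposition \ref{pr:compact}, the
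zeros of all the $X_t$ lie in some relatively compact open set
$\Omega=\{\ell<a\}$.

Let $x_0$ be a minimum of $\ell$. On $\partial\Omega$ we have
$d_x\ell(x-x_0)\ge a-\ell(x_0)>0$. So $\nabla\ell$ is homotopic to $x-x_0$ through
fields that do not vanish on $\partial\Omega$, and it has degree $1$ on $\Omega$.
Hence $X_0$ has degree $\pm1$, and so does $X_1$. Therefore $X_1$ has a zero,
which is a fixed point of $F$.

\subsection{Proof of Theorem \ref{tm:main}: filling is necessary.}

Suppose that $c\ne0$ satisfies $i(c,\lambda_j)=0$ for all $j$. Then $c$ and
$\lambda_j$ are supported in a common maximal lamination, so $E^c$ commutes with
the flow of $e^{\lambda_j}$ by (S1). Let $\gamma$ be a closed geodesic which
crosses $c$ and one of the $\lambda_j$, and put $h=\ell_\gamma\circ
E^c-\ell_\gamma$. By (E3),
\[
d_xh(e^{\lambda_j})=\int_\gamma(\cos\theta'-\cos\theta)\,d\lambda_j ,
\]
where $\theta$ is measured in $x$ and $\theta'$ is measured in $E^c(x)$.

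The integrand has a constant strict sign, by an argument of Kerckhoff
\cite{kerckhoff} which we recall. Place a leaf $l$ of $\lt_j$ on the imaginary
axis, and let $u<0<v$ be the endpoints of a lift of $\gamma$ that crosses it.
Since $l$ does not cross $\tilde c$, we can normalize the earthquake along $c$ to
fix the endpoints of $l$. Each of $u$ and $v$ is separated from $l$ by leaves of
$\tilde c$ of positive total measure. So both points are moved strictly along the
circle, in a direction which depends only on the orientation of $S$. Thus $v/|u|$
changes strictly, always in the same sense. The same is then true of
$\cos\theta$, which equals $(v-|u|)/(v+|u|)$ up to a universal sign.

It follows that $h$ is monotone along the $n$ successive earthquake paths from $x$
to $F(x)$, and strictly monotone along at least one of them. So $F(x)\ne x$. This
completes the proof of (1).

\subsection{Proof of Theorem \ref{tm:main}: uniqueness.}

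By adding zero laminations, we may assume that $n=3$. Let $x$ and $y$ be fixed
points of $F$. By (1), the laminations fill. We use the shear coordinates of a
maximal lamination which contains the support of $\lambda_3$. Put
\[
x'=E^{\lambda_1}(x),\qquad y'=E^{\lambda_1}(y),\qquad
\delta=y-x,\qquad\delta'=y'-x' .
\]
Since $E^{\lambda_3}$ is a translation and $x,y$ are fixed by $F$, we have
$E^{\lambda_2}(y')-E^{\lambda_2}(x')=\delta$. Theorem \ref{tm:mono}, applied to
$\lambda_1$ and to $\lambda_2$, gives
\[
\omega(\delta,\delta')\ge0,\qquad\omega(\delta',\delta)\ge0 .
\]
As $\omega$ is antisymmetric, both are equalities. So $E^{\lambda_1}$ translates
$[x,y]$ onto $[x',y']$, and $E^{\lambda_2}$ is a translation on $[x',y']$.
Therefore $F$ is a translation on $[x,y]$, and it fixes this segment pointwise.

If $x\ne y$, then by analyticity $F$ fixes the whole intersection of $\cT$ with
the line through $x$ and $y$. This set is not relatively compact in $\cT$, which
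contradicts (1). So $x=y$, and (2) is proved.

\subsection{Proof of Theorem \ref{tm:main}: four earthquakes.}

It is enough to treat $n=4$, since $E^\lambda=E^{\lambda/2}\circ E^{\lambda/2}$.

Let $m=2g-1$, and let $O$ be the orbifold torus with one cone point of order $m$.
The permutations $k\mapsto k+1$ and $k\mapsto-k$ of $\Z/m\Z$ have as commutator
$k\mapsto k+2$, which is an $m$-cycle. They define a connected orbifold covering
of $O$ of degree $m$. Its total space is a smooth surface of Euler characteristic
$1-m=2-2g$, which we identify with $S$. Pulling back metrics embeds the
Teichm\"uller space $\cT_O$ in $\cT$. The twist along a simple closed geodesic of
$O$ is the restriction of the earthquake along its preimage, with the same weight
on each component. So it suffices to find an example in $\cT_O$.

Let $a$ and $b$ be simple closed curves in $O$ that intersect once. Let $T_a$ and
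$T_b$ be the Dehn twists which act on $\cT_O$ by $T_a(y)=E^{\ell_a(y)a}(y)$ and
$T_b(y)=E^{\ell_b(y)b}(y)$. In the mapping class group $SL_2(\Z)$, with a suitable
basis,
\[
\phi=T_bT_a^2=\begin{pmatrix}1&0\\-1&1\end{pmatrix}
\begin{pmatrix}1&2\\0&1\end{pmatrix}
=\begin{pmatrix}1&2\\-1&-1\end{pmatrix}.
\]
So $\phi^2=-1$ is the elliptic involution, which acts trivially on $\cT_O$.

Take any $y\in\cT_O$, and put $p=2\ell_a(y)$, $q=\ell_b(y)$ and $x=T_a^{-2}(y)$.
Then $E^{pa}(x)=y$ and $E^{qb}(y)=\phi(x)$. Applying $\phi$ to these two
equalities, we see that $E^{q\phi(b)}\circ E^{p\phi(a)}$ sends $\phi(x)$ to
$\phi^2(x)=x$. Hence $x$ is a fixed point of
\[
E^{q\phi(b)}\circ E^{p\phi(a)}\circ E^{qb}\circ E^{pa}.
\]
This map depends on $y$ only through $\ell_a(y)$ and $\ell_b(y)$. Along a complete
twist line for $a$, the function $\ell_a$ is constant, and $\ell_b$ tends to
$+\infty$ at both ends. So two distinct points $y$ of this line give the same $p$
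and $q$. They yield two distinct fixed points of the same map, and (3) is proved.

\subsection{Proofs of Theorem \ref{tm:polygon} and Corollary \ref{cr:ads}.}

The map $\Phi_n$ is continuous by (E1), and $\Phi_n^{-1}(0)=\Delta$. The
projection to $x_1$ identifies its fiber over $(\lambda_j)$ with the set of fixed
points of $F$. By Theorem \ref{tm:main}(1), it maps $\cT^n\setminus\Delta$ onto
$\cFML_n$. The preimage of a compact subset of $\cFML_n$ is closed in $\cT^n$ and
disjoint from $\Delta$, and it is compact by Proposition \ref{pr:compact}. So the
map is proper. By Theorem \ref{tm:main}(2) and (3), it is injective exactly when
$n\le3$. A continuous proper bijection between manifolds is a homeomorphism, and
Theorem \ref{tm:polygon} follows.

Finally, consider two GHMC AdS structures with upper bending lamination $\lambda$,
and with right metrics $x$ and $y$. By \eqref{eq:mess}, their left metrics are
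$E^{2\lambda}(x)$ and $E^{2\lambda}(y)$. If their bending cocycles along $\nu$
agree, then $E^{2\lambda}(y)-E^{2\lambda}(x)=y-x$ in the shear coordinates of
$\nu$. So equality holds in \eqref{eq:mono}, and $x=y$ by the last assertion of
Theorem \ref{tm:mono}. The two structures have the same left and right metrics, so
they coincide. This proves Corollary \ref{cr:ads}.

\end{document}
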